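\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\renewcommand{\b}{\beta}
\renewcommand{\phi}{\varphi}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}
\title[Differentially transcendental Tracy--Widom distributions]{Tracy--Widom distributions that satisfy no algebraic differential equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Tracy--Widom distribution $F_\b$ is given by a Painlev\'e transcendent when $\b=1$, $2$ or $4$. We show that no description of this kind exists for general $\b$: when $\b$ is a transcendental number, $F_\b$ satisfies no algebraic differential equation. On the way we prove the asymptotic expansion of the right tail of $F_\b$ to all orders, for every $\b>0$.
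\end{abstract}

\maketitle

\section{Introduction}
Given $\b>0$, the \emph{Gaussian $\b$-ensemble} is the probability measure on $\R^N$ whose density is proportional to
$$\prod_{i<j}|\lambda_i-\lambda_j|^\b\prod_i e^{-\b\lambda_i^2/4}.$$
J. Ram\'irez, B. Rider and B. Vir\'ag proved that $N^{1/6}(\max_i\lambda_i-2\sqrt N)$ converges in law \cite{RRV}. The distribution function $F_\b$ of the limit is called the \emph{Tracy--Widom distribution} of parameter $\b$. The cases $\b=1$, $2$, $4$ go back to C. Tracy and H. Widom \cite{TW1,TW2}, who expressed them by means of the Hastings--McLeod solution of the Painlev\'e equation $q''=xq+2q^3$. For instance
$$F_2(x)=\exp\Big(-\int_x^\infty(t-x)q(t)^2\,dt\Big).$$

A well-known problem is to extend these formulas to arbitrary $\b$. A. Bloemendal and B. Vir\'ag characterized $F_\b$ by a linear partial differential equation in two variables, from which they recovered the formulas for $\b=2$ and $4$ \cite{BV}. I. Rumanov attached Lax pairs to this equation when $\b$ is an even integer \cite{Ru1}. For $\b=6$ he derived a formula involving $q$ and the solution of an auxiliary ordinary differential equation \cite{Ru2}; this case has been studied further in \cite{GIKM,IP}. These works concern special values of $\b$. In the opposite direction we know of no earlier result that excludes such a formula, for any value of $\b$.

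All these formulas define \emph{differentially algebraic} functions, that is, analytic functions $f$ for which
\begin{equation}\label{ade}
P\big(x,f,f',\ldots,f^{(r)}\big)=0
\end{equation}
for some nonzero polynomial $P$ with complex coefficients. When the total degree of $P$ is at most $d$, we call \eqref{ade} an \emph{equation of type $(r,d)$}. This class of functions contains the Painlev\'e transcendents. It is stable under algebraic operations, composition, differentiation and integration, and under solving algebraic differential equations with coefficients in the class (see \cite{Rub} for a survey). So the weakest form of the problem asks whether $F_\b$ is always differentially algebraic, the equation being allowed to depend on $\b$ in any way. The answer is no:

\begin{thm}\label{main}
Let $\b>0$ be a transcendental number. Then $F_\b$ is not differentially algebraic on any interval.

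In fact, for every $(r,d)$, the set of $\b>0$ such that $F_\b$ satisfies an equation of type $(r,d)$ on some interval is a finite set of algebraic numbers. It contains no prime number $n\geq5$ with $6n>r(r+1)$.
\end{thm}

The theorem does not say which algebraic numbers $\b$ give a differentially algebraic $F_\b$. Its proof uses the behaviour of $F_\b$ at $+\infty$. We set
$$\Lambda(x):=x^{-3\b/4}e^{-\frac23\b x^{3/2}}\quad\text{and}\quad c_\b:=\frac{\Gamma(\b/2)}{2\pi(4\b)^{\b/2}}.$$
L. Dumaz and B. Vir\'ag proved that $1-F_\b(x)=x^{o(1)}\Lambda(x)$ \cite{DV}. The constant $c_\b$ and a complete expansion were predicted by P. J. Forrester \cite{Fo} and by G. Borot and C. Nadal \cite{BN}, by matching with large deviation expansions. We need a proof of the complete expansion:

\begin{thm}\label{tail}
There are $g_0=1,g_1,g_2,\ldots\in\Q[t,t^{-1}]$ with the following property. For every $\b>0$, the function $F_\b$ is analytic on $\R$ and, when $x\to+\infty$,
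$$1-F_\b(x)\sim c_\b\,\widehat g_\b(x),\quad\text{where }\ \widehat g_\b(x):=\Lambda(x)\sum_{m\geq0}g_m(\b)x^{-3m/2}.$$
This asymptotic expansion may be differentiated any number of times.
\end{thm}

The strategy for Theorem \ref{main} comes from G. Rond \cite{Ro}. He showed that an algebraic flattening of a certain Bishop surface with transcendental invariant would persist for all but finitely many values of the invariant, including values where it is known not to exist. Specialization and conjugation of a parameter have also been used by R. Luo and J. Tian to prove differential transcendence for the Ising model in a field \cite{LT1,LT2}. In our case an equation for one transcendental $\b$ persists for every $\b$. The values at which we rule it out are the large prime numbers. There the derivative of $\widehat g_\b$ solves a linear differential equation, and we prove that its orbit under the Galois group has large dimension.

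Some of the tools are borrowed. The operators $L_\nu$ below are those of the quantum second Painlev\'e equation. Its polynomial solutions, and its symmetries given by fractional integrals, were studied by H. Nagoya \cite{Na1,Na2}. Linear equations of order $\b+1$ for eigenvalue densities, with $\b$ even, appear in \cite{RF}. The use of diagonal elements to decompose the Lie algebra of a Galois group follows N. Katz \cite{Ka}.

\section{Differentially algebraic series}
We collect here the algebraic facts needed for Theorem \ref{main}. If $y$ belongs to a differential field containing $\C(x)$, we denote by $\delta(y)$ the transcendence degree of $\C(x)(y,y',y'',\ldots)$ over $\C(x)$. Our main example of such a field is $\C((x^{-1/2}))$.

\begin{rem}\label{order}
If $y$ satisfies an equation of type $(r,d)$, then $\delta(y)\leq r$. Indeed, let $s\leq r$ be the least integer such that $y^{(s)}$ is algebraic over $\C(x)(y,\ldots,y^{(s-1)})$. Differentiating its minimal equation shows that $\C(x)(y,\ldots,y^{(s)})$ is stable under derivation.
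\end{rem}

The next lemma is the form that the specialization argument of \cite{Ro} takes here.

\begin{lem}\label{special}
Let $y_t$ be a Laurent series in $x^{-1/2}$ with coefficients in $\Q[t,t^{-1}]$. Let $Z_{r,d}$ be the set of $\b\in\C^*$ such that $y_\b$ satisfies an equation of type $(r,d)$. Then either $Z_{r,d}=\C^*$, or $Z_{r,d}$ is a finite set of algebraic numbers.
\end{lem}

\begin{proof}
Expand the monomials of degree at most $d$ in $x,y_t,\ldots,y_t^{(r)}$ in powers of $x^{-1/2}$. Their coefficients form a matrix over $\Q[t,t^{-1}]$, with one column for each monomial. We have $\b\in Z_{r,d}$ if and only if the columns are linearly dependent at $t=\b$. So $Z_{r,d}$ is the set of common zeros of the maximal minors, and these minors belong to $\Q[t,t^{-1}]$.
\end{proof}

We define differential polynomials by $Y_0(y)=1$ and $Y_{k+1}(y)=Y_k(y)'+yY_k(y)$, so that $g^{(k)}/g=Y_k(g'/g)$.

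\begin{lem}\label{formal}
Let $g$ be a smooth function without zeros near $+\infty$, with $g=O(x^{-N})$ for every $N$. Let $y\in\C((x^{-1/2}))$ be such that $g^{(k)}/g$ has the asymptotic expansion $Y_k(y)$ for every $k$. If $g$ satisfies an equation of type $(r,d)$, then $r\geq1$ and $y$ satisfies an equation of type $(r-1,rd)$.
\end{lem}

\begin{proof}
Let $P_0$ be the nonzero homogeneous part of lowest degree of $P$ with respect to $g,\ldots,g^{(r)}$, and let $h$ be this degree. Dividing the equation by $g^h$, we see that $P_0(x,1,g'/g,\ldots,g^{(r)}/g)=O(x^{-N})$ for every $N$. Hence
$$P_0\big(x,1,Y_1(y),\ldots,Y_r(y)\big)=0.$$
For $k\geq1$, $Y_k(y)$ has degree $k$ and is the sum of $y^{(k-1)}$ and of a polynomial in lower derivatives. So this relation is not trivial, and it has the required type.
\end{proof}

\begin{rem}\label{galois}
We recall some differential Galois theory \cite[Chapter 1 and Section 3.2]{PS}. Let $\mathcal L$ be a monic linear differential operator with coefficients in $\C[x]$, and let $V$ be the $\C$-vector space of its formal solutions at infinity. The differential field $K$ generated by $V$ over $\C(x)$ is a Picard--Vessiot field of $\mathcal L$, and such a field is unique up to isomorphism. Its Galois group $G$ is an algebraic subgroup of $\mathrm{GL}(V)$, with fixed field $\C(x)$.

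The group $G$ is connected if $\C(x)$ is algebraically closed in $K$. By the Galois correspondence, $\delta(v)=\dim G\cdot v$ for every $v\in V$. Moreover $G$ contains the \emph{formal monodromy} $\gamma$, which replaces $x$ by $e^{2\pi i}x$ in every formal solution. It also contains the \emph{exponential torus}, whose elements multiply each exponential factor $e^{q}$ by $\xi(q)$, where $\xi$ is any homomorphism from the additive group generated by these $q$ to $\C^*$.
\end{rem}

\begin{lem}\label{wronskian}
In the setting of Remark \ref{galois}, $G$ is connected. If $\omega$ is the Wronskian of a basis of a $G$-stable subspace of $V$, then $\omega'/\omega\in\C(x)$, and the coefficient of $1/x$ in its expansion at infinity is nonnegative.
\end{lem}

\begin{proof}
The analytic solutions of $\mathcal L$ are entire. So $K$ is isomorphic over $\C(x)$ to a field of meromorphic functions on $\C$, in which the elements of $V$ become entire functions. A meromorphic function on $\C$ that is algebraic over $\C(x)$ is rational, thus $G$ is connected. The elements of $G$ multiply $\omega$ by constants, so $\omega'/\omega\in\C(x)$. The coefficient of $1/x$ is the sum of the residues of $\omega'/\omega$ in $\C$. This is the number of zeros of the entire function $\omega$.
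\end{proof}

\section{The right tail}\label{sec:tail}
In this section we prove Theorem \ref{tail}. We set $b:=\b/2$, $\rho:=\sqrt x$ and, for $\nu\in\R$,
$$L_\nu:=\pa_x+\frac1b\,\pa_w^2+(x-w^2)\pa_w+\nu w.$$
Let $W$ be a standard Brownian motion. For $(x,w)\in\R^2$, consider the solution of
\begin{equation}\label{sde}
p_t=w+\int_x^t(s-p_s^2)\,ds+\frac2{\sqrt\b}W_{t-x},\qquad t\geq x.
\end{equation}
It is defined up to a time $\tau\leq\infty$, and it tends to $-\infty$ at $\tau$ if $\tau<\infty$. The generator of $(t,p_t)$ is $L_0$. The only property of $F_\b$ that we use is the following (\cite{RRV}, \cite[Theorem 1.7]{BV}):
\begin{equation}\label{rrv}
1-F_\b(x)=\lim_{w\to+\infty}u(x,w),\quad\text{where }\ u(x,w):=\PP_{x,w}(\tau<\infty).
\end{equation}
We first solve $L_\b H=0$ formally. An integral transform then turns the truncations of this solution into approximate solutions of $L_0U=0$, which we compare with $u$.

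\subsection*{Formal solutions}
For $k\geq0$ and $w>-\rho$, set
$$e_k:=(w+\rho)^{\b-k}(w-\rho)^k\quad\text{and}\quad j_k:=\b-2k.$$
On the finite linear combinations of the $e_k$ with constant coefficients, we define linear maps by $Je_k=j_ke_k$ and
\begin{align*}
De_k&=ke_{k-1}+j_ke_k-(\b-k)e_{k+1},\\
Qe_k&=-ke_{k-1}+\b e_k-(\b-k)e_{k+1}.
\end{align*}
Using $(w+\rho)-(w-\rho)=2\rho$, we find
$$\big((x-w^2)\pa_w+\b w\big)e_k=\rho Je_k,\qquad \pa_we_k=\frac{De_k}{2\rho},\qquad \pa_xe_k=\frac{Qe_k}{4x}.$$
Therefore, for such a combination $v$ and any $f(x)$,
\begin{equation}\label{action}
L_\b(fv)=f'v+\rho f\,Jv+\frac fx\,Bv,\quad\text{where }\ B:=\frac14\Big(Q+\frac2\b D^2\Big).
\end{equation}
The coefficient of $e_k$ in $Be_k$ is
$$\frac\b4+\frac{j_k^2-k(\b-k+1)-(k+1)(\b-k)}{2\b}=-\mu_k,\quad\text{where }\ \mu_k:=\frac12-\frac{3j_k^2}{4\b}.$$
By \eqref{action}, the series
\begin{equation}\label{Hk}
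\widehat H_k:=e^{-\frac23j_kx^{3/2}}x^{\mu_k}\sum_{m\geq0}x^{-3m/2}v_{k,m},\qquad v_{k,0}=e_k,
\end{equation}
is a formal solution of $L_\b\widehat H_k=0$ as soon as
\begin{equation}\label{rec}
(J-j_k)v_{k,m+1}+\Big(B+\mu_k-\frac{3m}2\Big)v_{k,m}=0\quad\text{for all }m\geq0.
\end{equation}
This recursion has a unique solution. Indeed, for $l\neq k$, the $e_l$-component of \eqref{rec} gives the $e_l$-component of $v_{k,m+1}$, after a division by $2(k-l)$. The $e_k$-component of \eqref{rec} holds for $m=0$ by the choice of $\mu_k$. For $m\geq1$ it gives the $e_k$-component of $v_{k,m}$ in terms of the other ones, after a division by $3m/2$. Thus each $v_{k,m}$ is a finite combination of the $e_l$, whose coefficients are Laurent polynomials in $\b$ over $\Q$.

Let $\widehat a_k$ be the series obtained by replacing every $e_l$ by $1$ in \eqref{Hk}. In particular
$$\widehat a_0=\rho\Lambda\sum_{m\geq0}a_m(\b)x^{-3m/2},\qquad a_0=1,\quad a_m\in\Q[t,t^{-1}].$$
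We define $\widehat g_\b$ by
\begin{equation}\label{ga}
\widehat g_\b^{\,\prime}=-\b\,\widehat a_0,
\end{equation}
that is, $g_0=1$ and $g_m=a_m-\big(\frac34+\frac{3(m-1)}{2t}\big)g_{m-1}$. For example $g_1(\b)=(18-39\b-20/\b)/48$, in agreement with \cite{BN}.

\subsection*{Approximate solutions}
Set $\Phi(w):=b(w^3/3-xw)$ and
$$\mathcal K\Psi(x,w):=\int_w^\infty(z-w)^b\,e^{\Phi(w)-\Phi(z)}\,\Psi(x,z)\,dz.$$

\begin{lem}\label{intertwine}
Let $\Psi$ be a smooth function whose derivatives of all orders have polynomial growth in $w$, locally uniformly in $x$. Then $L_{-2}\mathcal K\Psi=\mathcal KL_\b\Psi$.
\end{lem}

\begin{proof}
Set $\widetilde L_\nu:=\pa_x+b^{-1}\pa_w^2+(w^2-x)\pa_w+\nu w$. A direct computation gives $e^{-\Phi}L_\nu e^\Phi=\widetilde L_{\nu+2-b}$. We have $\mathcal K=e^\Phi Ie^{-\Phi}$, where $If(w):=\int_0^\infty s^bf(w+s)\,ds$. So we must prove that $\widetilde L_{-b}If=I\widetilde L_{b+2}f$ when $f$ decreases rapidly at $+\infty$. The operator $I$ commutes with $\pa_x$, $\pa_w$ and $x$, and an integration by parts gives
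$$\int_0^\infty s^b\big[(w+s)^2f'(w+s)+(b+2)(w+s)f(w+s)\big]ds=w^2If'-bw\,If.\qedhere$$
\end{proof}

Now we fix an integer $M\geq1$. The letters $C$ and $c$ denote positive constants that may depend on $\b$ and $M$. We set
$$A(x):=\rho\Lambda\sum_{m\leq M}a_m(\b)x^{-3m/2}.$$

\begin{lem}\label{approx}
There are $x_0$ and a smooth positive function $U$ on $[x_0,\infty)\times\R$, decreasing in $w$ and continuous up to $w=\pm\infty$, such that
\begin{enumerate}
\item $|L_0U|\leq\e(x)U$, where $\e(x):=Cx^{-1-3M/2}$;
\item $U(x,0)\leq e^{-x}$;
\item $U(x,-\infty)=1+O(x^{-3M/2})$;
\item $U(x,+\infty)=\b c_\b\int_x^\infty A(t)\,dt$.
\end{enumerate}
\end{lem}

\begin{proof}
Throughout the proof $x$ is large. Let $H$ be the sum of the terms of $\widehat H_0$ with $m\leq M$. For $w\geq0$ we have $|e_k|\leq e_0$. So, by \eqref{action} and \eqref{rec}, uniformly for $w\geq0$,
$$H=\rho\Lambda\,(w+\rho)^\b\big(1+O(x^{-3/2})\big)\quad\text{and}\quad|L_\b H|\leq Cx^{-1-3M/2}H.$$
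Let $\chi(w)$ be a smooth function with values in $[0,1]$, equal to $0$ for $w\leq0$ and to $1$ for $w\geq1$. We set $\Psi:=\chi H$ and $\phi:=\mathcal K\Psi$. Then $\phi>0$ everywhere.

We have $L_\b\Psi=\chi L_\b H+R_0$, where $R_0$ is supported in $0\leq w\leq1$ and $|R_0|\leq Cx\rho^{\b+1}\Lambda$. Thus $\mathcal KR_0=0$ for $w\geq1$. For $w\leq1$ we have
$$|\mathcal KR_0|\leq Cx\rho^{\b+1}\Lambda\,e^{\Phi(w)}(1-w)^be^{bx},\qquad
\phi\geq c\rho^{\b+1}\Lambda\,e^{\Phi(w)}(2-w)^be^{2bx},$$
where the lower bound comes from the integral over $2\leq z\leq3$. The kernel of $\mathcal K$ is positive, so Lemma \ref{intertwine} gives
\begin{equation}\label{errphi}
|L_{-2}\phi|\leq\e(x)\phi\quad\text{for all }w\in\R.
\end{equation}

When $w\to-\infty$, $\phi$ and its derivatives decrease faster than any power of $|w|$, locally uniformly in $x$. To study $w\to+\infty$ we write
$$\phi=\int_0^\infty s^b\exp\Big(-b\big[(w^2-x)s+ws^2+s^3/3\big]\Big)\Psi(x,w+s)\,ds$$
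and we substitute $s=\sigma/w^2$. Since $w^{-\b}\Psi\to A(x)$, dominated convergence gives, locally uniformly in $x$,
\begin{equation}\label{limits}
w^2\phi\to\lambda A(x),\qquad\pa_w\phi\to0,\qquad\pa_x\phi=O(w^{-2}),
\end{equation}
where $\lambda:=\Gamma(b+1)b^{-b-1}$. The same substitution shows that $\phi\leq C\rho\Lambda w^{-2}$ for $w\geq2\rho$. For $0\leq w\leq2\rho$ and $z\geq w$ we have
$$\Phi(w)-\Phi(z)=b\int_w^z(x-t^2)\,dt\leq\frac\b3x^{3/2}-b\max(z-2\rho,0),$$
so that $\phi\leq x^Ce^{-\b x^{3/2}/3}$ there. Hence the function
$$U_1(x,w):=\int_w^\infty\phi(x,z)\,dz+\lambda\int_x^\infty A(t)\,dt$$
is well defined and positive, and
\begin{equation}\label{small}
U_1(x,0)\leq x^Ce^{-\b x^{3/2}/3}.
\end{equation}

We have $\pa_wL_0=L_{-2}\pa_w$, and \eqref{limits} shows that $L_0U_1\to0$ when $w\to+\infty$. Therefore $L_0U_1=\int_w^\infty L_{-2}\phi$, and \eqref{errphi} gives $|L_0U_1|\leq\e U_1$. Letting $w\to-\infty$, we see that $\Theta(x):=U_1(x,-\infty)$ satisfies $|\Theta'|\leq\e\Theta$. So
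$$\Theta(x)=\Theta_\infty\big(1+O(x^{-3M/2})\big)$$
for some $\Theta_\infty>0$. By \eqref{small}, $\Theta_\infty$ is the limit, when $x\to\infty$, of
$$\int_{-\infty}^0\int_0^\infty(z-w)^be^{\Phi(w)-\Phi(z)}\Psi(x,z)\,dz\,dw.$$
The phase has a unique maximum, at $(w,z)=(-\rho,\rho)$, with value $\frac23\b x^{3/2}$, and $|\Phi''(\pm\rho)|=2b\rho$. Laplace's method gives
$$\Theta_\infty=\lim_{x\to\infty}(2\rho)^{b+\b}\,\rho\Lambda\,e^{\frac23\b x^{3/2}}\frac{\pi}{b\rho}=\frac{8^b\pi}b.$$
Since $\lambda/\Theta_\infty=\b c_\b$, the function $U:=U_1/\Theta_\infty$ has all the required properties.
\end{proof}

\subsection*{Comparison with the diffusion}
We need to know that the solution of \eqref{sde} does not stay negative for long.

\begin{lem}\label{linger}
There is $\theta<1$, depending only on $\b$, with the following property. For every $(x,w)$, every $s\geq x$ and every integer $n\geq1$,
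$$\PP_{x,w}\big(\tau>s+2n\ \text{ and }\ p_t\leq0\text{ for all }t\in[s,s+2n]\big)\leq\theta^n.$$
\end{lem}

\begin{proof}
By the Markov property we may assume that $s=x$ and $n=1$. Equation \eqref{sde} can be solved for each continuous path $W$. Let $\mathcal A$ be the set of paths on $[0,2]$ for which the event occurs, and set $h(t):=\sqrt\b\,t/2$.

Assume that $W$ and $W+h$ both belong to $\mathcal A$, and let $p$ and $\widetilde p$ be the corresponding solutions. Then $\Delta:=\widetilde p-p$ satisfies $\Delta(x)=0$ and $\Delta'=1-(p+\widetilde p)\Delta$, so $\Delta\geq0$. Since $-(p+\widetilde p)=\Delta-2\widetilde p\geq\Delta$, we get $\Delta'\geq1+\Delta^2$. This is impossible on an interval of length $2>\pi/2$.

Thus $\PP(W\in\mathcal A)+\PP(W+h\in\mathcal A)\leq1$. The Cameron--Martin formula and the Cauchy--Schwarz inequality give $\PP(W+h\in\mathcal A)\geq e^{-\b/2}\PP(W\in\mathcal A)^2$. So we may take for $\theta$ the positive root of $\theta+e^{-\b/2}\theta^2=1$.
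\end{proof}

\begin{proof}[Proof of Theorem \ref{tail}]
Let $x\geq x_0$ and $\e_1(t):=\int_t^\infty\e(s)\,ds$. By It\^o's formula and Lemma \ref{approx}, the processes $e^{\e_1(t)}U(t,p_t)$ and $e^{-\e_1(t)}U(t,p_t)$, stopped at $\tau$, are respectively a bounded supermartingale and a bounded submartingale. So they converge almost surely. If $\tau<\infty$, their limits are $1+O(x^{-3M/2})$ by (3). If $\tau=\infty$, then by Lemma \ref{linger} we have almost surely $p_t>0$ for arbitrarily large $t$, so their limits are $0$ by (2). Taking expectations we obtain, uniformly in $w$,
\begin{equation}\label{compare}
u(x,w)=U(x,w)\big(1+O(x^{-3M/2})\big).
\end{equation}
We let $w\to+\infty$ and use \eqref{rrv}, (4) and \eqref{ga}. This gives
\begin{equation}\label{remainder}
R(x):=1-F_\b(x)-c_\b\Lambda\sum_{m\leq M}g_m(\b)x^{-3m/2}=O\big(x^{-3M/2}\Lambda\big).
\end{equation}

Next we prove that $F_\b$ is analytic. Set $T:=\tau-x$ and fix $x_1\in\R$. By \eqref{compare} and (2), we have $u(s,z)\leq Ce^{-s}$ for all $z\geq0$ and all $s$. If $t<T<\infty$, then either $p\leq0$ on $[x+t/2,x+t]$, or $p$ is nonnegative at some time in this interval and explodes afterwards. By Lemma \ref{linger} and the strong Markov property,
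\begin{equation}\label{exptail}
\PP_{x,w}(t<T<\infty)\leq C_1e^{-ct}\quad\text{for }x\geq x_1,\ w\in\R,\ t\geq0,
\end{equation}
where $C_1$ depends on $x_1$ but $c$ does not.

Replacing $x$ by $x+\alpha$ has the same effect on $T$ as replacing $W_t$ by $W_t+\alpha\sqrt\b\,t/2$. Since $T$ is a stopping time, Girsanov's theorem gives, for real $\alpha$,
$$u(x+\alpha,w)=\E_{x,w}[X_\alpha;\,T<\infty],\qquad X_\alpha:=\exp\Big(\frac{\sqrt\b}2\alpha W_T-\frac\b8\alpha^2T\Big).$$
The functions $\alpha\mapsto\E_{x,w}[X_\alpha;\,T\leq n]$ are entire. For $\alpha=\alpha_1+i\alpha_2$ we have
$$\E_{x,w}\big[|X_\alpha|;\,n<T<\infty\big]=\E_{x+\alpha_1,w}\big[e^{\b\alpha_2^2T/8};\,n<T<\infty\big].$$
So, by \eqref{exptail}, there is $\eta\in(0,1)$ such that $u(\cdot,w)$ extends holomorphically to the strip $|\operatorname{Im}x|<\eta$. On each half-strip $\operatorname{Re}x\geq x_1$ it is bounded independently of $w$. By \eqref{rrv} and Vitali's theorem, the same holds for $F_\b$.

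It remains to bound the derivatives of $R$, which is holomorphic and bounded on the half-strip $\operatorname{Re}x\geq1$. For $x$ large, let $\Pi$ be the Taylor polynomial of $R$ at $x$, of degree $n:=\lceil x^2\rceil$. On $[x-1/x,x+1/x]$, Cauchy's estimates give $|R-\Pi|\leq C(\eta x)^{-n}$, and $\Lambda$ varies by a bounded factor. So $|\Pi|\leq Cx^{-3M/2}\Lambda(x)$ on this interval, by \eqref{remainder}. Markov's inequality for polynomials gives, for each fixed $k$,
$$|R^{(k)}(x)|=|\Pi^{(k)}(x)|\leq C(n^2x)^kx^{-3M/2}\Lambda(x)=O\big(x^{5k-3M/2}\Lambda(x)\big).$$
Since $M$ is arbitrary, the expansion may be differentiated $k$ times.
\end{proof}

\section{Proof of the main theorem}
We set
$$y_\b:=\widehat g_\b^{\,\prime}/\widehat g_\b=-\b x^{1/2}-\frac{3\b}{4x}+\cdots.$$
Since $g_0=1$, the coefficients of this series are Laurent polynomials in $\b$ over $\Q$, as required in Lemma \ref{special}. The obstruction at prime values of $\b$ is the following.

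\begin{lem}\label{prime}
Let $n\geq5$ be a prime number. If $\delta(y_n)\leq r-1$, then $r(r+1)\geq6n$.
\end{lem}

\begin{proof}
We use the notation of Section \ref{sec:tail} with $\b=n$. Then $e_0,\ldots,e_n$ are monic polynomials of degree $n$ in $w$, and their span is stable under $J$, $D$ and $Q$. So, for $0\leq k\leq n$, the series $\widehat H_k$ is a polynomial of degree $n$ in $w$, with leading coefficient
\begin{equation}\label{ak}
\widehat a_k=e^{-\frac23j_kx^{3/2}}x^{\mu_k}\big(1+O(x^{-3/2})\big).
\end{equation}
Here $O(x^{-3/2})$ denotes a formal power series in $x^{-3/2}$ without constant term.

For a polynomial $\sum_{i=0}^nh_i(x)w^i$, being annihilated by $L_n$ means that
$$h_i'+\frac2n(i+1)(i+2)h_{i+2}+(i+1)xh_{i+1}+(n-i+1)h_{i-1}=0\quad\text{for }0\leq i\leq n,$$
where $h_{-1}=h_{n+1}=h_{n+2}=0$. The equations for $i=n,\ldots,1$ express $h_{i-1}$ as the image of $h_n$ by a differential operator of order $n-i+1$, with polynomial coefficients and constant leading coefficient. The equation for $i=0$ then reads $\mathcal Lh_n=0$, where $\mathcal L$ is monic of order $n+1$ with coefficients in $\C[x]$. The $j_k$ are distinct, so $\widehat a_0,\ldots,\widehat a_n$ is a basis of the space $V$ of formal solutions of $\mathcal L$.

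Let $G$ be the Galois group of $\mathcal L$ and $\mathfrak g$ its Lie algebra. Set $V_0:=\mathfrak g\cdot\widehat a_0$ and $s:=\dim V_0$. By Remark \ref{galois} we have $s=\delta(\widehat a_0)$. By \eqref{ga} we have $\widehat a_0^{\,\prime}/\widehat a_0=y_n+y_n'/y_n$, thus
\begin{equation}\label{sr}
s\leq\delta(y_n)+1\leq r.
\end{equation}

We claim that $V_0$ is $G$-stable. The exponential torus consists of the maps $\widehat a_k\mapsto t^{j_k}\widehat a_k$, for $t\in\C^*$. Since $j_k^2=n^2-4nk+4k^2$, the square of the formal monodromy acts by
$$\gamma^2\widehat a_k=e^{4\pi i\mu_k}\widehat a_k=-\zeta^{k^2}\widehat a_k,\quad\text{where }\ \zeta:=e^{-12\pi i/n}.$$
Because $n\geq5$ is prime, $\zeta$ is a primitive $n$-th root of unity. Let $E_{lk}$ be the endomorphism of $V$ that sends $\widehat a_k$ to $\widehat a_l$ and the other basis vectors to $0$. We give it the degree
$$(l-k,\ l^2-k^2)\in\Z\times\Z/n\Z.$$
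Since $\mathfrak g$ is stable under conjugation by the torus and by $\gamma^2$, it is spanned by homogeneous elements.

When $l\neq k$, the degree determines $(l,k)$. This is clear if $|l-k|=n$. If $l-k=h$ with $0<|h|<n$, then $l^2-k^2=h(2k+h)$ determines $k$ modulo $n$, and $k$ ranges over at most $n$ consecutive integers. Consequently $\mathfrak g$ is spanned by diagonal matrices and by some of the $E_{lk}$. The torus shows that $\widehat a_0\in V_0$. So $V_0$ is spanned by the $\widehat a_k$ for $k$ in
$$S:=\{0\}\cup\{k\neq0\mid E_{k0}\in\mathfrak g\}.$$
Let $k\in S$ and $E_{lk}\in\mathfrak g$, with $0$, $k$, $l$ distinct. Then $E_{l0}=[E_{lk},E_{k0}]\in\mathfrak g$, so $l\in S$. Therefore $V_0$ is stable under $\mathfrak g$. By Lemma \ref{wronskian} the group $G$ is connected, and the claim follows.

The formal monodromy $\gamma$ changes the sign of $x^{3/2}$, so it sends $\widehat a_0$ to a nonzero multiple of $\widehat a_n$. By the claim, $S$ contains both $0$ and $n$.

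Let $\omega$ be the Wronskian of the $\widehat a_k$ for $k\in S$. The $j_k$ are odd, hence nonzero, and \eqref{ak} gives $\widehat a_k^{(i)}=(-j_k\rho)^i\,\widehat a_k\,(1+O(x^{-3/2}))$. The Vandermonde determinant of the $-j_k$ is not zero. So, up to a nonzero constant factor,
$$\omega=x^{s(s-1)/4}\prod_{k\in S}\widehat a_k\cdot\big(1+O(x^{-3/2})\big).$$
By Lemma \ref{wronskian}, the coefficient of $1/x$ in $\omega'/\omega$ is nonnegative. Since $j_0^2=j_n^2=n^2$, this gives
$$0\leq\frac{s(s-1)}4+\sum_{k\in S}\mu_k=\frac{s(s+1)}4-\frac3{4n}\sum_{k\in S}j_k^2\leq\frac{s(s+1)-6n}4.$$
Together with \eqref{sr}, this proves the lemma.
\end{proof}

Now we fix $(r,d)$. Let $\b>0$ be such that $F_\b$ satisfies an equation of type $(r,d)$ on some interval. By Theorem \ref{tail} the function $F_\b$ is analytic, so the equation holds on $\R$. Then $g:=(1-F_\b)/c_\b$ satisfies an equation of the same type. By Theorem \ref{tail} again, $g^{(k)}/g$ has the asymptotic expansion $\widehat g_\b^{(k)}/\widehat g_\b=Y_k(y_\b)$ for every $k$. So Lemma \ref{formal} shows that $r\geq1$ and that $\b$ belongs to the set $Z_{r-1,rd}$ of Lemma \ref{special}.

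By Remark \ref{order} and Lemma \ref{prime}, this set contains no prime $n\geq5$ with $6n>r(r+1)$. In particular it is different from $\C^*$, so it is a finite set of algebraic numbers by Lemma \ref{special}. As $(r,d)$ is arbitrary, $F_\b$ satisfies no algebraic differential equation when $\b$ is transcendental. This proves Theorem \ref{main}.\qed

\end{document}
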